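% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\pagewidth{125mm}
\pageheight{200mm}

\topmatter
\title
Sinh--Gordon equation and \\
Willmore stability of minimal tori
\endtitle
\endtopmatter
\document
\NoBlackBoxes

\head
1. Introduction
\endhead

This paper deals with local minima of the Willmore functional on immersed
tori in three-space. The functional is conformally invariant, and we write it
for surfaces in the unit sphere $S^3$ as $W=\int(1+H^2)\,d\mu$.

Taimanov (\cite{T}) showed that the modified Novikov--Veselov (mNV) flow
deforms tori without changing $W$. He conjectured that a torus which is not
stationary for this flow is never a local minimum. The absolute minimum has
since been found, by Marques and Neves in $S^3$ (\cite{MN}) and by Ni and Wang
in every codimension (\cite{NW}), but these theorems do not describe other
local minima. The classical critical points of $W$ are the minimal tori of
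$S^3$ and their conformal images. They exist in every spectral genus
(\cite{C}), and their instability was known in spectral genus one
(\cite{KSS}).

We prove that

\vskip3pt

{\it a minimal torus in $S^3$ is a local minimum of the Willmore functional if
and only if it is the Clifford torus or its diagonal double covering
(Theorems 1 and 2).}

\vskip3pt

Nothing is assumed about embeddedness, area, or the spectral curve, which may
be singular. At every other minimal torus the second variation has a negative
direction, and the number of such directions grows at least quadratically with
the spectral genus (Theorem 3).

Both minima are stationary for the mNV flow. Hence Taimanov's conjecture holds
for all tori conformally equivalent to minimal tori of $S^3$. We do not prove
it for the remaining Willmore tori (see chapter 5).

The proof sets two kinds of variations against each other. The first kind
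consists of squares of Bloch functions. If none of them decreases $W$, then the
position of the zeros of the quasimomentum differential is forced. For that
position a variation of the second kind, which changes the mean curvature by a
constant, does decrease $W$.

\head
2. Sinh--Gordon equation
\endhead

\subhead
2.1. Minimal tori and the linear problem
\endsubhead

Let $f:{\bold C}/\Gamma\to S^3$ be a conformal minimal immersion. Its Hopf
differential is a nonzero constant multiple of $dz^2$. After rescaling $z$, the
metric is $4e^{2u}dz\,d\bar z$, the principal curvatures are $\pm e^{-2u}$,
and the Gauss equation is
$$
u_{z\bar z}=e^{-2u}-e^{2u}.
\tag 2.1
$$
The torus is flat exactly when $u\equiv0$. The word {\it periodic} refers to
the lattice $\Gamma$, and $\langle\,\cdot\,\rangle$ is the mean value over
${\bold C}/\Gamma$ with respect to the flat measure.

Equation (2.1) is the compatibility condition, for every $\lambda\ne0$, of the
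system $\psi_z={\Cal U}\psi$, $\psi_{\bar z}={\Cal V}\psi$, where
$$
{\Cal U}=\pmatrix -u_z/2 & \lambda^{-1}e^{u}\\ e^{-u} & u_z/2\endpmatrix,
\qquad
{\Cal V}=\pmatrix u_{\bar z}/2 & -e^{-u}\\ -\lambda e^{u} & -u_{\bar z}/2
\endpmatrix .
\tag 2.2
$$
The Wronskian $\psi\wedge\chi=\psi_1\chi_2-\psi_2\chi_1$ of two solutions with
the same $\lambda$ is constant. For $|\lambda|=1$ the monodromy is unitary. If
$\psi$ is a solution for $\lambda$, then
$\tilde\psi=(-\bar\psi_2,\bar\psi_1)$ is a solution for $1/\bar\lambda$.

A nonzero solution is a {\it Bloch solution} with {\it multiplier} $h$ if
$\psi(z+\gamma)=h(\gamma)\psi(z)$ for all $\gamma\in\Gamma$.

\subhead
2.2. Products of solutions
\endsubhead

Let $\psi$ and $\chi$ be solutions with parameters $\lambda$ and $\mu$. Put
$$
\gathered
X=\psi_1\chi_2,\quad Y=\psi_2\chi_1,\quad
A=e^{-u}\psi_1\chi_1,\quad C=e^{-u}\psi_2\chi_2,\\
S=X+Y,\quad Z=X-Y,\quad \omega=A\,dz-C\,d\bar z .
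\endgathered
$$
When the arguments matter we write $S(\psi,\chi)$ and so on. By (2.2),
$$
\gathered
X_z=A+\lambda^{-1}e^{2u}C,\qquad X_{\bar z}=-C-\mu e^{2u}A,\\
Y_z=A+\mu^{-1}e^{2u}C,\qquad Y_{\bar z}=-C-\lambda e^{2u}A,\\
C_z=-A_{\bar z}=e^{-2u}S,\\
(e^{2u}A)_z=e^{2u}(\mu^{-1}X+\lambda^{-1}Y),\qquad
(e^{2u}C)_{\bar z}=-e^{2u}(\lambda X+\mu Y).
\endgathered
\tag 2.3
$$
In particular
$$
d\omega=0,\qquad d(\lambda X-\mu Y)=(\lambda-\mu)\,\omega ,
\tag 2.4
$$
and, with $c=\lambda/\mu$,
$$
-X_{z\bar z}=e^{-2u}S+e^{2u}(X+c^{-1}Y),\qquad
-Y_{z\bar z}=e^{-2u}S+e^{2u}(cX+Y).
\tag 2.5
$$
For $\mu=\lambda$ we obtain a closed system for the triple $(A,S,C)$:
$$
\gathered
S_z=2A+2\lambda^{-1}e^{2u}C,\qquad S_{\bar z}=-2C-2\lambda e^{2u}A,\\
C_z=-A_{\bar z}=e^{-2u}S,\\
(e^{2u}A)_z=\lambda^{-1}e^{2u}S,\qquad (e^{2u}C)_{\bar z}=-\lambda e^{2u}S.
\endgathered
\tag 2.6
$$
A solution of (2.6) is determined by its value at one point, and the binary
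form $e^uAt_1^2+St_1t_2+e^uCt_2^2$ splits there into linear factors. Therefore
every solution of (2.6) comes from a pair $\psi,\chi$, and
$S^2-4e^{2u}AC=(\psi\wedge\chi)^2$ does not depend on $z$.

\subhead
2.3. Spectral curve
\endsubhead

System (2.6) is the equation
$$
d\xi=[{\Cal U}dz+{\Cal V}d\bar z,\xi],\qquad
\xi=\pmatrix -S/2 & e^uA\\ -e^uC & S/2\endpmatrix .
$$
We use one result of the soliton theory, the finite type theorem of
Pinkall--Sterling and Hitchin (\cite{PS,H}, see also \cite{Bb,BFPP}):

{\it for every periodic real solution of (2.1) this equation has a nonzero
periodic solution which is a Laurent polynomial in $\lambda$.}

Such a solution is called a polynomial Killing field. Multiplying by a power of
$\lambda$, we make it a polynomial. We fix one of least degree and denote this
degree by $g+1$.

Let $P_n$ be the space of complex polynomials of degree at most $n$. For
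$r\in P_g$ put $r^*(\lambda)=\lambda^g\,\overline{r(1/\bar\lambda)}$.

\proclaim{Proposition 1}
After multiplication by a constant, the field $(A,S,C)$ has the following
properties.

1) It vanishes at no $\lambda\in{\bold C}$. The degrees of $A$ and $S$ are at
most $g$, and $S$ and $C$ are divisible by $\lambda$. If $u\not\equiv0$, then
$g\ge1$.

2) The polynomials $p=\langle A\rangle$ and $q=\langle C\rangle$ satisfy
$q=\lambda p^*$, $p(0)\ne0$, $p^*(0)\ne0$. In particular $\deg p=g$ and
$\deg q=g+1$.

3) We have $S^2-4e^{2u}AC=\lambda a(\lambda)$ with $a=-\kappa ss^*$, where
$\kappa>0$ and $s$ is a polynomial of degree $g$ with all zeros in
$0<|\lambda|<1$.
\endproclaim

Proof of Proposition 1.

If the field vanished at $\lambda_0$, we could divide it by
$\lambda-\lambda_0$. Denote the coefficients of $\lambda^k$ by $A_k,S_k,C_k$.
The lowest and highest powers of $\lambda$ in (2.6) give $C_0=S_0=0$ and
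$A_{g+1}=S_{g+1}=0$. Then $A_0$ is holomorphic and periodic, so it is a nonzero
constant, and $e^{2u}C_1=-A_0$. If $g=0$, then $S=0$ and $(e^{2u}A_0)_z=0$, so
$u$ is constant and $u\equiv0$. This proves 1).

A periodic polynomial solution of degree at most $g+1$ with $A_0=0$ is
divisible by $\lambda$, hence is zero. So the solutions of this degree form a
complex line. The map
$$
(A,S,C)(\lambda)\mapsto
\lambda^{g+1}\big(\overline{C(1/\bar\lambda)},\,-\overline{S(1/\bar\lambda)},\,
\overline{A(1/\bar\lambda)}\big)
$$
is an antilinear involution of this line, and we choose our field to be fixed
by it. Then $q=\lambda p^*$, $p(0)=A_0$ and
$p^*(0)=-A_0\langle e^{-2u}\rangle$. This proves 2).

The polynomial $a$ belongs to $P_{2g}$, with $a(0)=4A_0^2\ne0$ and
$a(\lambda)=\lambda^{2g}\overline{a(1/\bar\lambda)}$. On the unit circle
$\lambda^{-g}a=-|S|^2-4e^{2u}|A|^2<0$. This gives 3).

Proposition 1 is proved.

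The curve $y^2=\lambda a(\lambda)$ is the {\it spectral curve} of the torus.
Below a dot denotes $\lambda\,\partial/\partial\lambda$.

\proclaim{Proposition 2}
1) If $a(\alpha)=0$, there is a Bloch solution $\psi$ with parameter $\alpha$
such that $h^2=1$, $A=e^{-u}\psi_1^2$ and $C=e^{-u}\psi_2^2$.

2) Near a point where $\lambda a(\lambda)\ne0$, the field comes from Bloch
solutions $\psi,\chi$ which are holomorphic in $\lambda$, have multipliers
$h,h^{-1}$, and satisfy $\psi\wedge\chi=y$. For them
$$
d(\dot\psi\wedge\chi)=d(\dot\chi\wedge\psi)=\omega-\tfrac12dS,
\tag 2.7
$$
$$
\frac{\partial}{\partial\lambda}\log h(\gamma)=
\frac{p\gamma-q\bar\gamma}{\lambda y}.
\tag 2.8
$$
\endproclaim

Proof of Proposition 2.

If $a(\alpha)=0$, the two factors are proportional and can be taken equal.
Periodicity of the field then gives $\psi(z+\gamma)=\pm\psi(z)$.

If $\lambda a\ne0$, the factors are independent and can be chosen holomorphic
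in $\lambda$. A translation by $\gamma$ preserves both their symmetric product
and their Wronskian. So it cannot interchange the lines spanned by $\psi$ and
$\chi$, and it multiplies these solutions by mutually inverse numbers.

By (2.2),
$$
d(\dot\psi\wedge\chi)=(\dot{\Cal U}\psi)\wedge\chi\,dz+
(\dot{\Cal V}\psi)\wedge\chi\,d\bar z=
-\lambda^{-1}e^{2u}C\,dz+\lambda e^{2u}A\,d\bar z .
$$
This is symmetric in $\psi,\chi$ and equals $\omega-\frac12dS$ by (2.6). The
period of this closed form along $\gamma$ is $p\gamma-q\bar\gamma$, while the
increment of $\dot\psi\wedge\chi$ is $y\,\dot h(\gamma)/h(\gamma)$.

Proposition 2 is proved.

\head
3. Second variation of the Willmore functional
\endhead

\subhead
3.1. The quadratic form
\endsubhead

Let ${\Cal L}=-\Delta-2e^{-4u}-2$ be the Jacobi operator of $f$, where $\Delta$
is the Laplace--Beltrami operator. Weiner's formula (\cite{W}) for a normal
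variation $\varphi$ reads
$$
\delta^2W(\varphi)=\frac12\int\varphi\,{\Cal L}({\Cal L}+2)\varphi\,d\mu .
\tag 3.1
$$
The torus is {\it stable} if this form is nonnegative, which is necessary for a
local minimum. The {\it Willmore index} is the index of (3.1), that is, the
number of eigenvalues of ${\Cal L}$ in the interval $(-2,0)$.

Put
$$
M=-\partial\bar\partial-2e^{-2u},\qquad L=M-2e^{2u},\qquad J=Me^{-2u}L .
$$
The operator $J=Me^{-2u}M-2M$ is real, symmetric and elliptic. Since
${\Cal L}=e^{-2u}L$, the form (3.1) is a positive multiple of
$$
Q(\varphi)=\langle\bar\varphi\,J\varphi\rangle .
$$
We allow complex periodic $\varphi$, which does not change the index. By the
Cauchy--Schwarz inequality,
$$
\text{if the torus is stable and } J\varphi\not\equiv0,
\text{ then } Q(\varphi)>0 .
\tag 3.2
$$

\subhead
3.2. Variations given by Bloch solutions
\endsubhead

For the products of 2.2, formulas (2.5) give
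$$
LS=e^{2u}\big((c-1)X+(c^{-1}-1)Y\big).
\tag 3.3
$$
They also give $MX=-e^{-2u}Z+e^{2u}(X+c^{-1}Y)$ and
$MY=e^{-2u}Z+e^{2u}(cX+Y)$. Hence
$$
JS=(c^{-1}-c)\,e^{-2u}Z .
\tag 3.4
$$

\proclaim{Proposition 3}
Let the torus be stable and $0<|\lambda|<1$.

1) If $a(\lambda)=0$, then $|p(\lambda)|>|q(\lambda)|$.

2) If $a(\lambda)\ne0$, then the multiplier $h$ of Proposition 2 is not
unitary.
\endproclaim

Proof of Proposition 3.

Let $\psi$ be any Bloch solution with parameter $\lambda$ and $|h|=1$. For the
pair $(\psi,\tilde\psi)$ we have $c=|\lambda|^2$, and the function
$\varphi=S(\psi,\tilde\psi)=|\psi_1|^2-|\psi_2|^2$ is periodic. By (3.4),
$$
J\varphi=(|\lambda|^{-2}-|\lambda|^2)\,e^{-2u}(|\psi_1|^2+|\psi_2|^2)>0 .
$$
Put $v_1=e^{-u}\psi_1^2$ and $v_2=e^{-u}\psi_2^2$. Then (3.2) says that
$\langle|v_1|^2-|v_2|^2\rangle>0$.

Expand $v_1$ and $v_2$ in the exponentials with multiplier $h^2$. By (2.3) we
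have $\bar\partial v_1=-\partial v_2$, so their coefficients at every nonzero
frequency have equal moduli. By Parseval's identity the zero frequency must
occur, which means that $h^2=1$, and
$$
|\langle e^{-u}\psi_1^2\rangle|>|\langle e^{-u}\psi_2^2\rangle| .
\tag 3.5
$$
Together with Proposition 2 this proves 1).

Suppose that $a(\lambda)\ne0$ and $h$ is unitary. Then $h=h^{-1}$, so every
nonzero solution with parameter $\lambda$ is a Bloch solution and satisfies
(3.5). But $\langle e^{-u}\psi_1^2\rangle$ is a complex quadratic form on the
two-dimensional space of solutions, and it has a nontrivial zero. This is a
contradiction.

Proposition 3 is proved.

\subhead
3.3. Variations which change the mean curvature by a constant
\endsubhead

We return to the polynomial field. Let $\Omega$ be the periodic function with
zero mean such that $d\Omega=(A-p)\,dz-(C-q)\,d\bar z$. It is a polynomial in
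$\lambda$ of degree at most $g$. Put
$$
F=\Omega S-\tfrac12S^2-e^{2u}(\dot AC-A\dot C).
$$
By Proposition 1, $F/\lambda$ is a polynomial of degree at most $2g$ with
periodic coefficients.

\proclaim{Proposition 4}
The function $F$ satisfies
$$
LF=\lambda a\,e^{2u}+pS_{\bar z}-qS_z,\qquad
\langle e^{-2u}F\rangle=pq .
\tag 3.6
$$
\endproclaim

Proof of Proposition 4.

It suffices to consider points where $\lambda a\ne0$. Take $\psi,\chi$ as in
Proposition 2. Apply (3.3) to the pair $\psi(\lambda),\chi(\mu)$, differentiate
in $\lambda$ and put $\mu=\lambda$. Then do the same with $\psi$ and $\chi$
interchanged. We get
$$
LS=0,\qquad L\,S(\dot\psi,\chi)=ye^{2u},\qquad L\,S(\dot\chi,\psi)=-ye^{2u}.
$$
Thus $G=\frac y2\big(S(\dot\psi,\chi)-S(\dot\chi,\psi)\big)$ satisfies
$LG=\lambda ae^{2u}$. Substituting
$$
y\dot\psi=(\dot\psi\wedge\chi)\psi-(\dot\psi\wedge\psi)\chi,\qquad
-y\dot\chi=(\dot\chi\wedge\psi)\chi-(\dot\chi\wedge\chi)\psi ,
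$$
we obtain
$$
G=\tfrac12(\dot\psi\wedge\chi+\dot\chi\wedge\psi)\,S
-\chi_1\chi_2\,(\dot\psi\wedge\psi)-\psi_1\psi_2\,(\dot\chi\wedge\chi).
$$
The last two terms add up to $-e^{2u}(\dot AC-A\dot C)$. By (2.7) the
coefficient of $S$ is $pz-q\bar z+\Omega-S/2+\text{const}$. So
$G=F+(pz-q\bar z+\text{const})S$. Since $L(zS)=-S_{\bar z}$ and
$L(\bar zS)=-S_z$, the first formula follows.

For the second formula we use $e^{-2u}S=-A_{\bar z}$ and integrate by parts:
$$
\gathered
\langle e^{-2u}\Omega S\rangle=\langle A\Omega_{\bar z}\rangle
=pq-\langle AC\rangle,\\
\langle e^{-2u}S(\lambda)S(\mu)\rangle=
-2\langle A(\lambda)C(\mu)\rangle-2\mu\langle e^{2u}A(\lambda)A(\mu)\rangle .
\endgathered
$$
The left side of the last identity is symmetric in $\lambda,\mu$. Hence
$$
\langle A(\lambda)C(\mu)-A(\mu)C(\lambda)\rangle=
(\lambda-\mu)\langle e^{2u}A(\lambda)A(\mu)\rangle .
$$
Letting $\mu\to\lambda$ in these two identities, we find
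$$
-\tfrac12\langle e^{-2u}S^2\rangle=
\langle AC\rangle+\lambda\langle e^{2u}A^2\rangle,\qquad
\langle\dot AC-A\dot C\rangle=\lambda\langle e^{2u}A^2\rangle .
$$
The three terms of $\langle e^{-2u}F\rangle$ therefore add up to $pq$.

Proposition 4 is proved.

\proclaim{Proposition 5}
Let $\ell$ be a linear functional on $P_{2g}$ which vanishes on
$pP_{g-1}+qP_{g-1}$. Then the periodic function $\varphi=\ell(F/\lambda)$
satisfies
$$
J\varphi=-2\ell(a)e^{-2u},\qquad
Q(\varphi)=-2\,\ell(a)\,\overline{\ell(pp^*)} .
$$
\endproclaim

Proof of Proposition 5.

The degree of $S/\lambda$ is at most $g-1$. Divide (3.6) by $\lambda$ and apply
$\ell$. This gives $L\varphi=\ell(a)e^{2u}$ and
$\langle e^{-2u}\varphi\rangle=\ell(pp^*)$. It remains to note that
$M1=-2e^{-2u}$.

Proposition 5 is proved.

\head
4. Stable minimal tori
\endhead

\subhead
4.1. Zeros of the quasimomentum differential
\endsubhead

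\proclaim{Proposition 6}
If the torus is stable, then all $g$ zeros of $p$ lie in the open unit disc.
\endproclaim

Proof of Proposition 6.

Suppose that $p(\lambda_0)=0$ with $|\lambda_0|=1$. Then $q(\lambda_0)=0$ and
$a(\lambda_0)\ne0$. Apply Proposition 5 to the functional of evaluation at
$\lambda_0$. We get $J\varphi\not\equiv0$ and $Q(\varphi)=0$, contrary to
(3.2). So $p$ has no zeros on the unit circle. Let $m$ be the number of its
zeros inside.

Define $w\in{\bold C}$ by $\log|h(\gamma)|=\operatorname{Re}(w\gamma)$ for all
$\gamma\in\Gamma$. By (2.8),
$$
dw=p\,\theta-\overline{q\,\theta},\qquad \theta=\frac{d\lambda}{\lambda y}.
\tag 4.1
$$
Replacing $h$ by $h^{-1}$ changes the sign of $w$, and $h^{\pm1}$ are the
eigenvalues of the monodromy. So $w^2$ is a single-valued continuous function
of $\lambda\ne0$. It vanishes on the unit circle and at the zeros of $a$. By
Proposition 3 it has no other zeros in $0<|\lambda|<1$. We compute its winding
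numbers along three kinds of circles.

1) {\it A small circle about a zero $\alpha$ of $s$.} Here
$|p(\alpha)|>|q(\alpha)|$, so $p\gamma-q\bar\gamma\ne0$ at $\alpha$ for
$\gamma\ne0$. Along a ray to $\alpha$ the multiplier tends to $\pm1$, so the
integral of (2.8) converges. This is possible only if $\alpha$ is a simple zero
of $a$. Thus $s$ has $g$ distinct zeros. With $\lambda=\alpha+t^2$, formula
(4.1) gives
$$
w=b\,p(\alpha)\,t-\overline{b\,q(\alpha)\,t}+O(|t|^3),\qquad b\ne0 .
$$
The first term dominates, so the winding number of $w^2$ is that of
$t^2=\lambda-\alpha$, namely $1$.

2) {\it A small circle about $0$.} Put $\lambda=t^2$. Since $p(0)\ne0$,
$q(0)=0$ and $a(0)\ne0$, we have $w=b/t+O(1)$ with $b\ne0$. The winding number
of $w^2$ is $-1$.

3) {\it The circle $|\lambda|=\rho$ with $\rho<1$ close to $1$.} The derivative
of $w$ along the unit circle is zero, so (4.1) gives $\overline{q/y}=-p/y$
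there. The radial derivative of $w$ is then $2p/y$. Hence
$$
\frac{w^2}{(\log\rho)^2}\to\frac{4p^2}{\lambda a}
$$
uniformly as $\rho\to1$. The winding number of $w^2$ is $2m-(g+1)$.

The function $w^2$ has no zeros between these circles. Therefore
$2m-(g+1)=g-1$, and $m=g$.

Proposition 6 is proved.

\subhead
4.2. Instability of non-flat tori
\endsubhead

We come to the main result.

\proclaim{Theorem 1}
Every non-flat minimal torus immersed in $S^3$ is unstable for the Willmore
functional. Equivalently, its Jacobi operator has an eigenvalue in $(-2,0)$.
\endproclaim

Proof of Theorem 1.

Suppose that the torus is stable. By Proposition 6 the zeros of $p$ lie in
$0<|\lambda|<1$. The zeros of $q=\lambda p^*$ are then the origin and $g$ points
outside the closed unit disc, counted with multiplicity. For $R\in P_{2g}$ put
$$
\ell(R)=\sum_{q(\beta)=0}\operatorname{Res}_{\beta}\frac{R\,d\lambda}{pq}.
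$$
This functional vanishes on $qP_{g-1}$, since there are then no poles at the
zeros of $q$. It vanishes on $pP_{g-1}$ by the residue theorem, since
$\deg q=g+1$. Also $\ell(pp^*)=\operatorname{Res}_0d\lambda/\lambda=1$. By
Propositions 5 and 1 there is a periodic function $\varphi$ with
$$
Q(\varphi)=-2\ell(a)=2\kappa\,\ell(ss^*).
\tag 4.2
$$
We show that this number is negative.

Consider the sesquilinear form $B(r_1,r_2)=\ell(r_1r_2^*)$ on $P_g$. The sum of
the residues outside the unit disc is the difference of the integrals over a
large circle and over the unit circle. This gives
$$
B(r,r)=2\operatorname{Re}\frac{r(0)r^*(0)}{p(0)p^*(0)}
-\frac1{2\pi}\int_{|\lambda|=1}\frac{|r|^2}{|p|^2}\,|d\lambda| .
\tag 4.3
$$
So $B$ is Hermitian, and $B(r,r)\le0$ whenever $r(0)=0$.

The torus is not flat, so $g\ge1$ and $s$ has a zero $\alpha$. Note that
$q(\alpha)\ne0$. Define $K\in P_g$ by
$$
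K^*(\lambda)=\frac{q(\lambda)p(\alpha)-p(\lambda)q(\alpha)}{\lambda-\alpha},
\quad\text{so that}\quad
K(\lambda)=\frac{p(\lambda)\overline{p(\alpha)}-q(\lambda)\overline{q(\alpha)}}
{1-\bar\alpha\lambda}.
$$
For every $r\in P_g$ the residue theorem gives
$$
B(r,K)=-q(\alpha)\sum_{q(\beta)=0}\operatorname{Res}_\beta
\frac{r(\lambda)\,d\lambda}{(\lambda-\alpha)\,q(\lambda)}=r(\alpha).
$$
Hence, by Proposition 3,
$$
B(s,K)=0,\qquad
B(K,K)=\frac{|p(\alpha)|^2-|q(\alpha)|^2}{1-|\alpha|^2}>0 .
$$
The polynomial $r=K(0)s-s(0)K$ vanishes at the origin. By (4.3),
$$
0\ge B(r,r)=|K(0)|^2B(s,s)+|s(0)|^2B(K,K).
$$
Since $s(0)\ne0$, we conclude that $\ell(ss^*)=B(s,s)<0$. By (4.2),
$Q(\varphi)<0$, contrary to stability.

Theorem 1 is proved.

\subhead
4.3. Clifford torus and its diagonal double covering
\endsubhead

A flat minimal torus has $u\equiv0$. Up to an isometry of $S^3$ and a change of
parameters it is
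$$
f(x_1,x_2)=\frac1{\sqrt2}(e^{ix_1},e^{ix_2}),\qquad x\in{\bold R}^2/\Gamma,
\tag 4.4
$$
where $\Gamma\subset2\pi{\bold Z}^2$ has finite index. For
$\Gamma=2\pi{\bold Z}^2$ this is the Clifford torus, with $W=2\pi^2$. The
lattice generated by $(2\pi,2\pi)$ and $(2\pi,-2\pi)$ gives its {\it diagonal
double covering}, with $W=4\pi^2$.

\proclaim{Theorem 2}
For a minimal torus immersed in $S^3$ the following are equivalent:

1) it is a local minimum of $W$ among all immersed tori, in the $C^\infty$
topology;

2) it is stable;

3) it is congruent to the Clifford torus or to its diagonal double covering.
\endproclaim

Proof of Theorem 2.

Clearly 1) implies 2). Assume 2). By Theorem 1 the torus has the form (4.4).
The eigenfunctions of ${\Cal L}$ are $e^{ik\cdot x}$, where $k$ runs over the
dual lattice $\Gamma^*\supset{\bold Z}^2$, and the eigenvalues are $2|k|^2-4$.
So stability means that
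$$
\Gamma^*\ \text{contains no point with}\ 1<|k|^2<2 .
\tag 4.5
$$

Let $k\in\Gamma^*\setminus{\bold Z}^2$, and let $d_1\ge d_2$ be the distances
of its coordinates from ${\bold Z}$. Then $0<d_1\le1/2$. The class
$k+{\bold Z}^2$ contains a point of squared length $d_1^2+(1+d_2)^2>1$, so by
(4.5)
$$
d_1^2+(1+d_2)^2\ge2 .
$$
As $d_1\le1/2$, this gives $d_2>3/10$. As $d_2\le d_1$, it gives $d_1>7/20$.
Then one coordinate of $2k$ is at distance $1-2d_1<3/10$ from ${\bold Z}$, and
the first bound, applied to $2k$, forces $2k\in{\bold Z}^2$. Hence
$d_1=d_2=1/2$. So $\Gamma^*$ is either ${\bold Z}^2$ or
${\bold Z}^2\cup({\bold Z}^2+(\frac12,\frac12))$, which is 3).

Assume 3). The squared lengths in these two lattices are integers or belong to
$\frac12+2{\bold Z}$, so (4.5) holds. In both cases the kernel of $\delta^2W$
corresponds to the eight points of ${\bold Z}^2$ with $|k|^2=1$ or $2$. It is
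spanned by the components $\nu_i$ of the unit normal and by the functions
$f_i\nu_j-f_j\nu_i$. These are the normal components of the conformal vector
fields of $S^3$. On the orthogonal complement of the kernel the Fourier
expansion gives $\delta^2W(\varphi)\ge\varepsilon\|\varphi\|^2_{H^2}$ with
$\varepsilon>0$.

An immersion close to $f$ is, after a change of parameters, the normal graph of
a small function $\varphi$. By the implicit function theorem, a conformal
transformation close to the identity makes $\varphi$ orthogonal to the kernel.
The integrand of $W$ is a smooth function of the 2-jet of $\varphi$, so for
small $\varphi$
$$
W=W(f)+\tfrac12\delta^2W(\varphi)+
O\big(\|\varphi\|_{C^2}\|\varphi\|^2_{H^2}\big)\ge W(f).
$$

Theorem 2 is proved.

\subhead
4.4. Index and spectral genus
\endsubhead

\proclaim{Theorem 3}
Let $g_0$ be the geometric genus of the spectral curve of a minimal torus in
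$S^3$. Then the Willmore index of the torus is at least $g_0(g_0-6)/4$.
\endproclaim

Proof of Theorem 3.

We may assume that $g_0>6$. Let $\alpha_1,\dots,\alpha_n$ be the distinct zeros
of $s$, so that $n\ge g_0$. Let $\psi^i$ be the corresponding Bloch solutions
from Proposition 2. Their multipliers $h_i$ lie in
$\operatorname{Hom}(\Gamma,\pm1)$ and divide the indices into four classes, of
sizes $n_1,\dots,n_4$.

For all $i<j$ with $h_i=h_j$ take the pair $(\psi^i,\tilde\psi^j)$, and also
the pair $(\psi^i,\psi^j)$ unless $\alpha_i=-\alpha_j$. Each chosen pair has
$c\ne\pm1$ and gives a periodic function $S$. The number $N$ of pairs satisfies
$$
N\ge\sum_{k=1}^4\Big(n_k(n_k-1)-\frac{n_k}2\Big)\ge\frac{n(n-6)}4
\ge\frac{g_0(g_0-6)}4 .
$$

First we show that $Q$ vanishes on the span $E$ of these functions. For any two
pairs,
$$
e^{-2u}Z(\psi,\chi)S(\psi',\chi')\,d\bar z\wedge dz=
\omega(\psi,\psi')\wedge\omega(\chi,\chi')+
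\omega(\psi,\chi')\wedge\omega(\chi,\psi').
$$
Suppose that the two solutions in each pair have the same multiplier $\pm1$. By
(2.4) and the Stokes theorem, a term on the right has zero integral if one of
its factors involves two different parameters. So, by (3.4),
$\langle S(\psi',\chi')\,JS(\psi,\chi)\rangle=0$ unless the two unordered pairs
of parameters coincide. Now
$\overline{S(\psi,\chi)}=-S(\tilde\psi,\tilde\chi)$, and the map
$\lambda\mapsto1/\bar\lambda$ takes no chosen pair of parameters to a chosen
one. Hence $Q=0$ on $E$.

Next we show that the $N$ functions $Z$ are linearly independent. By (2.5),
$$
-Z_{z\bar z}=(1-c)e^{2u}(X+c^{-1}Y),\qquad
L(X+c^{-1}Y)=(c^{-1}-1)e^{-2u}Z .
\tag 4.6
$$
So $Z$ is an eigenfunction of $-e^{2u}Le^{-2u}\partial\bar\partial$ with
eigenvalue $c+c^{-1}-2$. It is therefore enough to consider a relation
$\sum b_\nu Z_\nu=0$ among pairs with the same value of $c+c^{-1}$. Reversing
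some pairs, we may assume that they all have the same $c$. Their first
parameters $\lambda_\nu$ are then distinct.

Put $X^{(k)}=\sum b_\nu\lambda_\nu^{-k}X_\nu$, and define $Y^{(k)}$, $A^{(k)}$,
$C^{(k)}$ in the same way. The relation and (4.6) give $X^{(0)}=Y^{(0)}=0$,
because $c\ne\pm1$. Suppose that $X^{(k)}=Y^{(k)}=0$. The formulas (2.3) for
$X_z$ and $Y_z$ give $A^{(k)}=C^{(k+1)}=0$. The formulas for $C_z$ and
$(e^{2u}A)_z$ then give
$$
X^{(k+1)}+Y^{(k+1)}=0,\qquad cX^{(k+1)}+Y^{(k+1)}=0 .
$$
By induction all four sums vanish for every $k\ge1$. By the Vandermonde
determinant $b_\nu(X_\nu,Y_\nu,A_\nu,C_\nu)=0$ for each $\nu$, and so
$b_\nu=0$.

By (3.4) it follows that $\dim E=N$ and that $J$ is injective on $E$. If
$\varphi\in E$ is orthogonal to the negative eigenspaces of $J$, then
$Q(\varphi)=0$ implies $J\varphi=0$, so $\varphi=0$. Hence the index is at
least $N$.

Theorem 3 is proved.

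\head
5. Local minima of the Willmore functional
\endhead

In \cite{T} minima are considered up to conformal transformations, and it is
shown there (subchapter 4.3) that the Clifford torus is stationary for the mNV
flow. The diagonal double covering has the same Weierstrass potential, so it is
stationary too. Thus Theorem 2 proves the conjecture of \cite{T} for the
conformal images of minimal tori of $S^3$. It also shows that stationarity is
not sufficient, since all other coverings of the Clifford torus are unstable.
The relation between stability and spectral genus was taken up again by Heller
and Pedit (\cite{HP}).

The closest earlier results are the following.

1) Weiner (\cite{W}) derived (3.1) and proved that the Clifford torus is
stable. The diagonal double covering is considered by Kusner and Wang in their
study of Willmore stability (\cite{KW2}). We claim no novelty for the
elementary computation with flat tori in 4.3.

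2) Brendle (\cite{Br}) proved that the Clifford torus is the only embedded
minimal torus in $S^3$. So all tori in Theorem 1 have self-intersections.

3) Kilian, Schmidt and Schmitt (\cite{KSS}, Theorem 7.1) proved Theorem 1 in
spectral genus one. They computed $W$, in terms of elliptic integrals, along a
family of tori of constant mean curvature. The variation in Proposition 5 is an
infinitesimal form of such a family, in arbitrary genus.

4) Kusner and Wang (\cite{KW1}) showed that the minimal tori which are Willmore
stable in $S^4$ are the Clifford torus and the isotropic ones. For a torus in
$S^3$, stability in $S^4$ is a stronger requirement than ours, as the diagonal
double covering shows.

Several of our tools are also known. Products of solutions of the linear
problem are the standard source of Jacobi fields in the soliton theory. The
winding number of $p/q$ on the unit circle was used as an invariant of spectral
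curves by Carberry and Schmidt (\cite{CS}). The polynomial $K$ is the classical
Schur--Cohn kernel. Theorem 3 is parallel to the quadratic lower bound for the
area in terms of the spectral genus, due to Ferus, Leschke, Pedit and Pinkall
(\cite{FLPP}).

There are Willmore tori which are not conformally equivalent to minimal tori of
$S^3$, such as those of Pinkall (\cite{P}) and of Babich and Bobenko
(\cite{BB}). Our argument does not cover them. In particular, Proposition 6
uses that the monodromy is unitary for $|\lambda|=1$, while for a general
Willmore torus it lies in the noncompact conformal group. We expect the answer
to be the same.

\proclaim{Conjecture}
Up to conformal transformations, the Clifford torus and its diagonal double
covering are the only stable Willmore tori in $S^3$.
\endproclaim

\Refs
\widestnumber\key{BFPP}

\ref\key BB \by M. Babich and A. Bobenko
\paper Willmore tori with umbilic lines and minimal surfaces in hyperbolic
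space \jour Duke Math. J. \vol 72 \yr 1993 \pages 151--185 \endref

\ref\key Bb \by A. I. Bobenko
\paper All constant mean curvature tori in $R^3$, $S^3$, $H^3$ in terms of
theta-functions \jour Math. Ann. \vol 290 \yr 1991 \pages 209--245 \endref

\ref\key Br \by S. Brendle
\paper Embedded minimal tori in $S^3$ and the Lawson conjecture
\jour Acta Math. \vol 211 \yr 2013 \pages 177--190 \endref

\ref\key BFPP \by F. Burstall, D. Ferus, F. Pedit and U. Pinkall
\paper Harmonic tori in symmetric spaces and commuting Hamiltonian systems on
loop algebras \jour Ann. of Math. \vol 138 \yr 1993 \pages 173--212 \endref

\ref\key C \by E. Carberry \paper Minimal tori in $S^3$
\jour Pacific J. Math. \vol 233 \yr 2007 \pages 41--69 \endref

\ref\key CS \by E. Carberry and M. U. Schmidt
\paper The prevalence of tori amongst constant mean curvature planes in $R^3$
\jour J. Geom. Phys. \vol 106 \yr 2016 \pages 352--366 \endref

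\ref\key FLPP \by D. Ferus, K. Leschke, F. Pedit and U. Pinkall
\paper Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue
estimates and energy estimates of harmonic 2-tori
\jour Invent. Math. \vol 146 \yr 2001 \pages 507--593 \endref

\ref\key HP \by L. Heller and F. Pedit
\paper Towards a constrained Willmore conjecture
\paperinfo arXiv:1705.03217 \endref

\ref\key H \by N. J. Hitchin \paper Harmonic maps from a 2-torus to the 3-sphere
\jour J. Differential Geom. \vol 31 \yr 1990 \pages 627--710 \endref

\ref\key KSS \by M. Kilian, M. U. Schmidt and N. Schmitt
\paper Flows of constant mean curvature tori in the 3-sphere: the equivariant
case \paperinfo arXiv:1011.2875 \endref

\ref\key KW1 \by R. Kusner and P. Wang
\paper On the index of minimal 2-tori in the 4-sphere
\paperinfo arXiv:1803.01615 \endref

\ref\key KW2 \by R. Kusner and P. Wang
\paper Willmore stability of minimal surfaces in the $n$-sphere
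\paperinfo arXiv:2611.26238 \endref

\ref\key MN \by F. C. Marques and A. Neves
\paper Min-max theory and the Willmore conjecture
\jour Ann. of Math. \vol 179 \yr 2014 \pages 683--782 \endref

\ref\key NW \by R. Ni and P. Wang
\paper The Willmore conjecture for 2-tori in the $n$-sphere
\paperinfo arXiv:2612.14351 \endref

\ref\key P \by U. Pinkall \paper Hopf tori in $S^3$
\jour Invent. Math. \vol 81 \yr 1985 \pages 379--386 \endref

\ref\key PS \by U. Pinkall and I. Sterling
\paper On the classification of constant mean curvature tori
\jour Ann. of Math. \vol 130 \yr 1989 \pages 407--451 \endref

\ref\key T \by I. A. Taimanov
\paper Modified Novikov--Veselov equation and differential geometry of surfaces
\paperinfo arXiv:dg-ga/9511005 \endref

\ref\key W \by J. L. Weiner \paper On a problem of Chen, Willmore, et al.
\jour Indiana Univ. Math. J. \vol 27 \yr 1978 \pages 19--35 \endref

\endRefs

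\enddocument
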